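\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,vmargin=3cm,hmargin=2.5cm]{geometry}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\R}{\mathbb{R}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\rmd}{\mathrm{d}}
\newcommand{\En}{\mathcal{E}}
\newcommand{\Alg}{\mathcal{A}}
\newcommand{\Tri}{\mathcal{T}}
\newcommand{\Path}{\mathcal{P}}
\newcommand{\cro}{\operatorname{cr}}

\begin{document}

\title{\bf Convex projective surfaces from oriented chord diagrams}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The chord diagrams of the double-scaled SYK model are a discrete form of hyperbolic geometry. We construct a rank-two counterpart with positive weights on every closed surface of genus at least two. Its configurations are null-homologous systems of oriented curves, weighted by $q^E$ for a local energy $E$ that involves crossings and a height function. We prove that as $q\to1$ they satisfy a large deviation principle whose rate function vanishes exactly on the Hitchin component of $\mathrm{SL}(3,\R)$, the space of convex real projective structures. Equivalently, these structures are the extremals of a sharp inequality between the entropy and the energy of a geodesic current. The proof rests on an exact enumeration, in every genus, by an integral over copies of $\mathrm{SU}(3)$.
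\end{abstract}

\section{Introduction}

The moments of the double-scaled Sachdev--Ye--Kitaev model (\emph{DSSYK}) are sums over chord diagrams with a weight $q$ for each crossing \cite{BINT}. For $q$ close to $1$ the number of chords between two points plays the role of a hyperbolic distance. The model is thus a discretization of Jackiw--Teitelboim gravity, the $\mathrm{SL}(2,\R)$ theory whose classical solutions are hyperbolic surfaces. Budd \cite{Budd} connected it to random geometry by identifying chord numbers with boundary distances in a planar map model. The weights of that model alternate in sign, and he asked for a model that stays under control as $q\to1$ and for a theory on surfaces other than the disk.

Hyperbolic geometry is the rank-one case of a larger theory. For $\mathrm{SL}(3,\R)$ the place of Teichm\"uller space is taken by the Hitchin component \cite{Hit}, a cell of dimension $16g-16$ whose points are the convex real projective structures on a surface of genus $g$ \cite{Gol,CG}. The associated gravitational theory has an extra field of spin three \cite{GGS}. Higher-rank chord rules are known for the disk partition function \cite{LMSS}, and Hitchin representations can be encoded by measures on geodesics \cite{Lab,BCLS2}. We know of no earlier model of random curves or maps from which these geometries emerge.

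The purpose of this work is to give such a model. We orient the chords and add one local term to the crossing number. The weights are positive, they make no reference to projective geometry, and the model remains exactly solvable. As $q\to1$ its dominant configurations turn out to be precisely the convex projective surfaces.

\subsection{Main result}

Let $S=\Pi\backslash\HH$ be a closed oriented surface of genus $g\geq2$ with an auxiliary hyperbolic metric, and write $|\chi|=2g-2$. A \emph{multicurve} $\Gamma$ is a finite multiset of primitive oriented closed geodesics. It is \emph{balanced} if its homology class vanishes. We draw $\Gamma$ by pushing coinciding geodesics apart into parallel copies and splitting multiple points into double points. Let $\cro(\Gamma)$ be the number of crossings. To a complementary region $R$ we assign
\[
\kappa(R)=\#\{\text{corners of }R\}-4\chi(R),\qquad\text{so that}\quad\sum_R\kappa(R)=4|\chi|.
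\]
A balanced multicurve has a \emph{height function} $f$ on its regions, which increases by $1$ from the right to the left of each curve. It is unique up to a real constant. We define the \emph{energy} by
\begin{equation}\label{eq:energy}
\En(\Gamma,f)=\frac12\cro(\Gamma)+\frac34\sum_R\kappa(R)f(R)^2,\qquad E(\Gamma)=\min_f\En(\Gamma,f).
\end{equation}
It does not depend on the auxiliary metric (Lemma~\ref{lem:hyp}). If all regions are disks, then $\Gamma$ is dual to a quadrangulation with labelled vertices, in which each face contributes $\frac12$ and each vertex $v$ contributes $\frac34(\deg v-4)f(v)^2$. For a plane curve with its winding numbers, Viro's formulas \cite{Viro} identify $\En$ with the combination $2J^++J^--3$ of Arnold's invariants.

Limits of multicurves are \emph{currents} \cite{Bon}. These are $\Pi$-invariant Radon measures on the space of oriented geodesics $(x,y)$, where $x\neq y\in\partial\HH$, with the weak-$*$ topology. We identify a current $\mu$ with a finite invariant measure of the geodesic flow on $T^1S$. Its total mass $|\mu|$ extends the length of a multicurve. Its \emph{entropy} $h(\mu)$ is $|\mu|$ times the Kolmogorov--Sinai entropy of $\mu/|\mu|$. A current is again called balanced if its homology class vanishes. We will see that $E$ extends to a continuous quadratic form on balanced currents.

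A \emph{convex projective structure} identifies $S$ with $\varrho(\Pi)\backslash\Omega$, where $\Omega\subset\R P^2$ is a properly convex domain and $\varrho:\Pi\to\mathrm{SL}(3,\R)$. It is hyperbolic when $\Omega$ is an ellipse. Each $x\in\partial\HH$ determines a point of $\partial\Omega$ and the tangent line there, which we represent by a vector $\xi(x)$ and a covector $\eta(x)$. The \emph{Liouville current} $\mu_\Omega$ \cite{Lab,BCLS2} is given, for $x,x',y,y'$ in counterclockwise order, by
\begin{equation}\label{eq:liouville}
\mu_\Omega\big([x,x']\times[y,y']\big)=\frac12\log\frac{(\xi(x)\cdot\eta(y))\,(\xi(x')\cdot\eta(y'))}{(\xi(x)\cdot\eta(y'))\,(\xi(x')\cdot\eta(y))}.
\end{equation}
It determines the structure, so the set $\mathcal H$ of all these currents is a copy of the Hitchin component.

\begin{theorem}\label{thm:main}
Fix $\ell>2\pi^2|\chi|$ and let $q=e^{-\lambda}$. Choose $\Gamma_\lambda$ among the balanced multicurves of length at most $\ell/\lambda$ with probability $q^{E(\Gamma)}/Z_\lambda$. As $\lambda\downarrow0$ we have $\lambda\log Z_\lambda\to\pi^2|\chi|$. The current $\lambda\Gamma_\lambda$ satisfies a large deviation principle on the balanced currents of length at most $\ell$, with speed $1/\lambda$ and rate function
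\[
I(\mu)=\pi^2|\chi|+E(\mu)-h(\mu).
\]
Moreover, $I(\mu)=0$ if and only if $\mu\in\mathcal H$.
\end{theorem}

\noindent
So $\lambda\Gamma_\lambda$ lies in any given neighbourhood of $\mathcal H$ up to an exponentially small probability, and every convex projective structure within the cutoff is reached at subexponential cost. Some cutoff is needed because $E$ is invariant under the mapping class group.

The theorem also describes distances. In the quadrangulation dual to $\Gamma$, the shortest cycle homotopic to $\gamma\in\Pi$ has length $i(\Gamma,\gamma)$, the geometric intersection number. If $s_1>s_2>s_3$ are the eigenvalues of $\varrho(\gamma)$, then $i(\mu_\Omega,\gamma)=\log(s_1/s_3)$, which is twice the Hilbert length of $\gamma$. Every subsequential limit of $(\frac\lambda2\,i(\Gamma_\lambda,\gamma))_{\gamma\in\Pi}$ is therefore the Hilbert length spectrum of a random convex projective surface.

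\paragraph{An entropy inequality.}
Behind Theorem~\ref{thm:main} is a variational characterization of the Hitchin component.

\begin{theorem}\label{thm:ineq}
Every balanced current satisfies
\[
h(\mu)^2\leq4\pi^2|\chi|\,E(\mu).
\]
If $h(\mu)>0$, equality holds if and only if $\mu$ is a multiple of the Liouville current of a convex projective structure. For all such structures, $h(\mu_\Omega)=2E(\mu_\Omega)=2\pi^2|\chi|$.
\end{theorem}

\noindent
Even $E\geq0$ is not apparent from \eqref{eq:energy}, since triangular regions contribute negatively. Torkaman \cite{Tor} has bounded the entropy of a current in terms of its self-intersection number, and Aougab and Souto \cite{AS} studied the related problem of counting curves by their crossings. It is known that $\mu_\Omega$ maximizes entropy for a flow built from the given representation $\varrho$ \cite{PS,BCLS2}. Theorem~\ref{thm:ineq} exhibits a single functional, defined without any representation, that is maximized by these currents and by nothing else.

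\paragraph{Exact enumeration.}
The inequality comes from an identity at finite $q$, which also holds in genus one. Let $\Tri$ be a triangulation of $S$ with a single vertex $p$. A multicurve in $S\setminus\{p\}$ is a multiset of primitive oriented closed non-backtracking paths in the dual graph of $\Tri$. It is balanced if it crosses each edge $e$ the same number $n_e$ of times in both directions. We then let $E_p(\Gamma)=\En(\Gamma,f)$, computed in a normal drawing (Section~\ref{sec:normal}) with $f(p)=0$. We also let $m(\Gamma)=\prod(1+\min(i,j))$, where the product is over unoriented curves and $i,j$ are the multiplicities of the two orientations.

Put $t=q^2$ and $(a)_\infty=\prod_{k\geq0}(1-at^k)$. For $z\in\mathrm{SU}(3)$ with eigenvalues $z_1,z_2,z_3$ define
\begin{equation}\label{eq:density}
\rho_q(z)=(t)_\infty^3\,\frac{\prod_{i\neq j}(tz_i/z_j)_\infty}{\prod_i(-qz_i)_\infty(-q/z_i)_\infty}.
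\end{equation}
This is a probability density with respect to the Haar measure $\rmd z$. Let $V_n$ consist of the real polynomials of degree at most $n$ in $\operatorname{Re}\operatorname{tr}z$ and $\operatorname{Im}\operatorname{tr}z$ that are orthogonal in $L^2(\rho_q\rmd z)$ to all those of degree less than $n$. Let $K_n(z,z')$ be the reproducing kernel of $V_n$.

\begin{theorem}\label{thm:exact}
For $0<q<1$ and any integers $n_e\geq0$, the balanced multicurves in $S\setminus\{p\}$ with edge counts $(n_e)$ satisfy
\[
\sum_\Gamma m(\Gamma)\,q^{E_p(\Gamma)}=\int\prod_{\text{edges }e}K_{n_e}\big(z_{T(e)},z_{T'(e)}\big)\prod_{\text{triangles }T}\rho_q(z_T)\,\rmd z_T,
\]
where $T(e)$ and $T'(e)$ are the triangles on the two sides of $e$.
\end{theorem}

\noindent
On the torus, for instance, both sides equal $2+2q^3$ for the edge counts $(1,1,1)$ and $4+4q^2$ for $(1,1,2)$. The spaces $V_n$ take over the role that the $q$-Hermite polynomials have in \cite{Budd}.

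\paragraph{The role of the heights.}
The coefficient $\frac34$ in \eqref{eq:energy} is critical. To see this, let $E_\theta=\frac12(1-\theta)\cro+\theta E$, which multiplies that coefficient by $\theta$. Here $\cro(\mu)=\frac12i(\mu,\mu)$.

\begin{corollary}\label{cor:theta}
For $0\leq\theta<1$ the balanced maximizers of $h-E_\theta$ are the Liouville currents of hyperbolic structures. For $\theta=1$ they form $\mathcal H$. For $\theta>1$ no hyperbolic structure is a maximizer.
\end{corollary}

\subsection{Questions}

\begin{enumerate}
\item Theorem~\ref{thm:main} determines where the limit lives, but not its law. \emph{Does $\lambda\Gamma_\lambda$ converge in law, and how is the limit related to Goldman's symplectic volume on $\mathcal H$?}
\item Our crossing weights are given by the Cartan matrix of $\mathfrak{sl}_3$ (Lemma~\ref{lem:normal}). \emph{Is there a positive model for the Hitchin components of other groups?}
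\item Oriented chords also appear in the complex SYK model \cite{BNR}. \emph{Is there a system of fermions with joint spectral density $\rho_q$?}
\end{enumerate}

\subsection{Idea of the proof and outline}

In Section~\ref{sec:energy} we rewrite the energy in two ways. The first uses hyperbolic angles and extends to currents. The second uses a triangulation and gives weight $q^2$ to a crossing of strands that travel in the same direction and $q^{-1}$ to a crossing of strands that travel in opposite directions. Both are variants of known formulas for Arnold's invariants \cite{Viro,LP}.

In Section~\ref{sec:enum} we prove Theorem~\ref{thm:exact}. For these two weights the words that record the strands crossing an edge obey the quantum Serre relations. As a result, gluing a triangle to two edges is a commutative product, which we identify with the product of class functions on $\mathrm{SU}(3)$. The minimum of $\rho_q$ is $e^{-(\pi^2+o(1))/\lambda}$, and this gives the bound $h-E\leq\pi^2|\chi|$.

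In Section~\ref{sec:convex} we determine the case of equality. A maximizer is an equilibrium state for a potential generated by the maximizer itself. This condition is a form of the $A_2$ Toda equations, much as Mallows permutations lead to the Liouville equation \cite{Sta}. The classical solution of the Toda equations \cite{LS} then produces a convex curve in $\R P^2$. The results that we quote from the literature are stated in Appendix~\ref{sec:facts} as (F1)--(F7).

\section{Multicurves and currents}\label{sec:energy}

\subsection{The energy of a current}

A balanced current $\mu$ has a bounded height function $f_\mu$, defined almost everywhere on $S$ and normalized to have mean zero. The difference $f_\mu(y)-f_\mu(x)$ is the mass of the geodesics with $y$ on their left and $x$ on their right, minus the mass of those with the opposite property. If $\mu$ has no atoms, then by Poincar\'e recurrence it gives no mass to the geodesics through any one point of $\HH\cup\partial\HH$. In that case $f_\mu$ is continuous.

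Let $\varphi\in(0,\pi)$ be the angle between the directions of two crossing geodesics. For balanced $\mu$ and $\nu$ we set
\begin{equation}\label{eq:B}
B(\mu,\nu)=\iint\Big(2-\frac{3\varphi}{\pi}\Big)\rmd\mu\,\rmd\nu+\frac3\pi\int_Sf_\mu f_\nu\,\rmd A,
\end{equation}
where the first integral is over ordered crossing pairs modulo $\Pi$.

\begin{lemma}\label{lem:hyp}
The form $B$ is continuous. For a balanced multicurve $\Gamma$ and $c\in\R$,
\[
\En(\Gamma,f_\Gamma+c)=\tfrac12B(\Gamma,\Gamma)+3|\chi|c^2.
\]
In particular $E(\mu)=\frac12B(\mu,\mu)$ extends the energy. The number $E(\Gamma)$ is independent of the hyperbolic metric.
\end{lemma}

\begin{proof}
If $\mu$ and $\nu$ converge, then $\mu\times\nu$ converges vaguely on the space of crossing pairs. Its total mass $i(\mu,\nu)$ converges as well \cite{Bon}, so integrals of bounded continuous functions converge. The height functions converge almost everywhere and stay bounded. Hence $B$ is continuous.

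By the Gauss--Bonnet formula, a region with geodesic sides and corner angles $\alpha$ has $\frac\pi2\kappa(R)=\operatorname{area}(R)+\sum(\alpha-\frac\pi2)$. Around a crossing, two corners have angle $\varphi$ and a common height $f_0$, and the other two have angle $\pi-\varphi$ and heights $f_0\pm1$. The sum of $(\alpha-\frac\pi2)f^2$ over these four corners is $\pi-2\varphi$. Letting the perturbation in the drawing tend to zero, we obtain
\[
\En(\Gamma,f)=\sum_{\text{crossings}}\Big(2-\frac{3\varphi}\pi\Big)+\frac3{2\pi}\int_Sf^2\,\rmd A.
\]
This is the claim, because $S$ has area $2\pi|\chi|$. Finally, $E(\Gamma)$ is continuous in the metric by this formula, and $16|\chi|E(\Gamma)$ is an integer by \eqref{eq:energy}.
\end{proof}

\subsection{The energy in a triangulation}\label{sec:normal}

A drawing of a multicurve in $S\setminus\{p\}$ is \emph{normal} if its arcs in each triangle are simple and join different sides, and any two lifts to the universal cover of $S\setminus\{p\}$ cross at most once. Such drawings exist: perturb the geodesics of a cusped metric, and use small circles for loops around $p$. Their crossings correspond to the \emph{linked pairs}, the pairs of lifts whose ends alternate, taken modulo deck transformations. Two linked lifts cross a common sequence of edges. We put $\varepsilon=1$ if they do so in the same direction and $\varepsilon=-1$ otherwise.

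At a corner of a triangle $T$, count the arcs that cut it off, with sign $+$ if the corner is on their right and $-$ otherwise. For a balanced multicurve the three corners give the same number $k_T$.

\begin{lemma}\label{lem:normal}
In any normal drawing of a balanced multicurve, with $f(p)=0$,
\[
\En(\Gamma,f)=\sum_{\text{linked pairs}}\frac{1+3\varepsilon}2+\frac32\sum_Tk_T^2.
\]
\end{lemma}

\begin{proof}
Sliding a strand over a crossing changes $\sum\kappa f^2$ by a third finite difference of the square function, which is zero. Any two drawings of a chord diagram in which chords cross at most once are related by such moves \cite{CIM}. We may therefore assume that all crossings lie in thin strips along the edges. The middle of each triangle $T$ then contains three disjoint bundles of arcs, around a central region of height $k_T$.

Writing $f_0$ for the mean height around a crossing, \eqref{eq:energy} becomes
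\[
\En(\Gamma,f)=\sum_{\text{crossings}}(2+3f_0^2)-3\sum_R\chi(R)f(R)^2.
\]
The region of $p$ does not contribute. Any other region retracts onto a graph that runs between neighbouring strands. This graph has a trivalent vertex at each triangle centre in the region, and a leaf wherever the two neighbouring strands meet in a crossing. So a centre contributes $-\frac12$ to $\chi(R)$ and a leaf contributes $\frac12$. The centres give $\frac32\sum k_T^2$. The two leaves at a crossing have height $f_0$ if $\varepsilon=1$, and heights $f_0\pm1$ if $\varepsilon=-1$. The crossing therefore contributes $2$ or $-1$, respectively.
\end{proof}

\subsection{Multicurves near a given current}

Let $N_\lambda(O)$ be the number of balanced multicurves on $S$ with $\lambda\Gamma\in O$.

\begin{lemma}\label{lem:count}
Let $\mu$ be a balanced current. Every neighbourhood $O$ of $\mu$ satisfies $\liminf_{\lambda\to0}\lambda\log N_\lambda(O)\geq h(\mu)$. For every $\delta>0$, some neighbourhood satisfies $\limsup_{\lambda\to0}\lambda\log N_\lambda(O)\leq h(\mu)+\delta$.
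\end{lemma}

\begin{proof}
For the lower bound we may assume $\mu\neq0$. By (F4), any neighbourhood $O'$ of $\mu$ contains $\lambda\gamma$ for at least $e^{(h(\mu)-o(1))/\lambda}$ closed orbits $\gamma$. If $O'$ is small, then so is the homology class $\lambda[\gamma]$. Adding $O(\|[\gamma]\|)$ copies of curves from a fixed homology basis, suitably oriented, gives a balanced $\Gamma$ with $\lambda\Gamma\in O$. Each $\Gamma$ arises from boundedly many $\gamma$.

For the upper bound use (F3) to choose $F$ with pressure $P(-F)<0$ and $\int F\rmd\mu<h(\mu)+\delta$. Let $O$ be the set of currents on which this last inequality holds. Then
\[
N_\lambda(O)\,e^{-(h(\mu)+\delta)/\lambda}\leq\sum_\Gamma e^{-\int F\rmd\Gamma}=\prod_{\gamma\text{ primitive}}\big(1-e^{-\int_\gamma F}\big)^{-1}<\infty.\qedhere
\]
\end{proof}

\section{Enumeration}\label{sec:enum}

\subsection{Preliminaries on words}

Walking along an edge, we record a letter $U$ when the height goes up and a letter $D$ when it goes down. The \emph{charge} of a word is the number of $U$'s minus the number of $D$'s. Walking in the opposite direction gives the word $a^\dagger$, obtained by reversing $a$ and exchanging the two letters.

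A pair of equal letters has crossing weight $q^2$, and a pair of different letters has crossing weight $q^{-1}$. For words $a$ and $b$, let $w(a,b)$ be the product of these weights over all pairs of a letter of $a$ and a letter of $b$. Let $(a,b)$ be the sum, over letter-preserving bijections from $a$ to $b$, of the product of the weights of the inverted pairs. Finally, let $\Delta a=\sum a'\otimes a''$ be the sum over all splittings of $a$ into two subwords, with a crossing weight for each letter of $a''$ that precedes a letter of $a'$. We suppress these coefficients in the notation.

Sorting bijections according to which letters go to which factor gives
\begin{align}
(a,bc)&=\sum(a',b)(a'',c),\label{eq:adjoint}\\
(ab,cd)&=\sum w(a'',b')\,(a',c')(a'',d')(b',c'')(b'',d'').\label{eq:mackey}
\end{align}
Let $\Alg$ be the span of all words modulo the radical of the symmetric form $(\cdot,\cdot)$. By \eqref{eq:adjoint}, concatenation and $\Delta$ descend to $\Alg$. The map $\dagger$ preserves the form and reverses products. We write $\langle a,b\rangle=(a^\dagger,b)$.

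The structure of $\Alg$ is given by (F1). In terms of
\[
X=q^{1/2}(UD-qDU),\qquad Y=q^{1/2}(DU-qUD),
\]
its relations read $XU=qUX$, $DX=qXD$, $YD=qDY$ and $UY=qYU$. It follows that $XY=YX$. We also have
\begin{equation}\label{eq:UD}
(1-t)\,UD=q^{-1/2}(X+qY),\qquad(1-t)\,DU=q^{-1/2}(Y+qX).
\end{equation}
Let $\Alg_n$ be spanned by the words of length $2n$ and charge zero. These relations show that the elements $M_{i,j}=X^iY^j$ with $i+j=n$ span $\Alg_n$. Since $\dim\Alg_n=n+1$, they form a basis.

For $a,b,c$ of charge zero we define the \emph{triangle amplitude}
\begin{equation}\label{eq:triangle}
W(a,b,c)=\sum q^{3k^2/2}\,\langle a'',b'\rangle\langle b'',c'\rangle\langle c'',a'\rangle,
\end{equation}
where $k$ is the charge of $a'$. For words, it is a sum over the oriented chord diagrams in a triangle whose sides read $a,b,c$ counterclockwise and in which no chord joins a side to itself. Their weights are those of Lemma~\ref{lem:normal}.

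\subsection{Gluing triangles}

\begin{proposition}\label{prop:glue}
Place $W$ on each triangle of $\Tri$ and contract along each edge $e$ using dual bases of $\Alg_{n_e}$ for $\langle\cdot,\cdot\rangle$. The result is $\sum_\Gamma m(\Gamma)q^{E_p(\Gamma)}$, summed over the balanced multicurves with edge counts $(n_e)$.
\end{proposition}

\begin{proof}
Let $\Path_r$ be the set of non-backtracking paths in the dual graph that cross $r+1$ edges of $\Tri$, up to reversal. Thus $\Path_0$ is the set of edges and $\Path_1$ is the set of corners. No path is its own reverse. A path in $\Path_{r-1}$ has two extensions in $\Path_r$ at each end, and a path in $\Path_r$ has two truncations in $\Path_{r-1}$.

A \emph{load of level $r\geq1$} assigns to each path of $\Path_r$ a number of strands in each direction. We require that for every path of $\Path_{r-1}$ the two extensions at one end carry the same totals as the two at the other end. To such a load $\sigma$ we attach a number $N(\sigma)$. Place the form $(ab,cd)$ on each path of $\Path_{r-1}$, where $a,b$ belong to the extensions at one end and $c,d$ to those at the other, all read in the same transverse direction. Then contract along each path of $\Path_r$ using dual bases of the graded piece of $\Alg$ prescribed by $\sigma$. A change of transverse direction is implemented by $\dagger$, so the choice of directions does not matter.

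Expand the three pairings in \eqref{eq:triangle} in dual bases. By \eqref{eq:adjoint}, each side of a triangle is then paired with a product of two elements, one for each adjacent corner. The contraction in the statement therefore equals
\[
\sum_{\sigma}q^{\frac32\sum_Tk_T^2}\,N(\sigma),
\]
summed over the loads of level $1$ with edge counts $(n_e)$.

Now let $\sigma$ have level $r$, and apply \eqref{eq:mackey} at every path of $\Path_{r-1}$. The four pairings on its right-hand side correspond to the four ways of extending this path at both ends. Their degrees thus form a load $\sigma'$ of level $r+1$ that refines $\sigma$. Expand these pairings in dual bases too. By \eqref{eq:adjoint}, each of $a,b,c,d$ is paired with a product of two basis elements, and the contraction along a path of $\Path_r$ pairs two such products. These are exactly the forms that define $N(\sigma')$. Hence
\begin{equation}\label{eq:unfold}
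N(\sigma)=\sum_{\sigma'\text{ refining }\sigma}N(\sigma')\prod_{\Path_{r-1}}w.
\end{equation}
The factor $w$ at a path is the product of the crossing weights between the strands that join it on the left and leave on the right, and those that do the opposite.

We iterate \eqref{eq:unfold}. The total number of strands does not change. The number of occupied paths cannot decrease, so it stabilizes after boundedly many steps. Indeed, if it is the same at two successive levels, then each occupied path has exactly one occupied extension at each end. All further refinements are then unique and have trivial factors $w$. The occupied paths form disjoint cycles, which are distinct primitive closed curves with constant multiplicities $(i,j)$ in the two directions. Conversely, a multicurve determines its loads at all levels by counting subpaths. So sequences of successive refinements correspond bijectively to multicurves.

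On a final cycle the contraction is the trace of the identity on the piece of $\Alg$ of degree $(i,j)$, which is $1+\min(i,j)$. This gives $m(\Gamma)$. Each linked pair has contributed its crossing weight exactly once in \eqref{eq:unfold}, namely at the maximal path shared by the two lifts. Lemma~\ref{lem:normal} completes the proof.
\end{proof}

\subsection{The triangle amplitude as an integral}

Write $(t)_i=(1-t)\cdots(1-t^i)$, $e_1=\operatorname{tr}z$ and $e_2=\overline{e_1}$. We define polynomials $p_{i,j}$ in $e_1,e_2$ by
\begin{equation}\label{eq:gen}
G(u,v)=\sum_{i,j\geq0}p_{i,j}(z)\frac{u^iv^j}{(t)_i(t)_j}=\frac{(uv)_\infty(-qu)_\infty(-qv)_\infty}{\prod_{k=1}^3(uz_k)_\infty(v/z_k)_\infty}.
\end{equation}
Let $a\mapsto p_a$ be the linear map that sends $M_{i,j}$ to $p_{i,j}$.

\begin{proposition}\label{prop:integral}
For $a,b,c$ of charge zero,
\[
\langle a,b\rangle=\int p_ap_b\,\rho_q\,\rmd z,\qquad W(a,b,c)=\int p_ap_bp_c\,\rho_q\,\rmd z.
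\]
After complexification, $a\mapsto p_a$ is an isomorphism from $\Alg_n$ onto $V_n$.
\end{proposition}

\begin{proof}
With $k$ as in \eqref{eq:triangle}, define a product with unit $1$ by
\[
a\star b=\sum q^{3k^2/2}\langle a'',b'\rangle\,a'b''.
\]
By \eqref{eq:adjoint} it satisfies $\langle a\star b,c\rangle=W(a,b,c)$ and $\langle a\star b,1\rangle=\langle a,b\rangle$.

\emph{Associativity.} For words $a,b,c,d$, both $W(a\star b,c,d)$ and $W(a,b\star c,d)$ are sums over the chord diagrams in a quadrilateral with these sides in which no chord joins a side to itself. Two crossing chords that end on a common side have the same weight in both sums. Let $k$ and $r$ be the charges on $a$ of the chords from $a$ to $d$ and from $a$ to $c$. Let $s$ be the charge on $b$ of the chords from $b$ to $d$. In the first sum the two triangles have central heights $k+r$ and $k+s$, and the crossings between the last two families of chords have $\sum\varepsilon=rs$. In the second sum the heights are $k$ and $k+r+s$, and $\sum\varepsilon=-rs$. The weights agree because
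\[
(k+r)^2+(k+s)^2+rs=k^2+(k+r+s)^2-rs.
\]
Since $\langle\cdot,\cdot\rangle$ is nondegenerate, $\star$ is associative.

\emph{A recurrence.} Define $\partial_U,\partial_D$ as the coefficients of the terms $U\otimes\partial_Ua$ and $D\otimes\partial_Da$ in $\Delta a$. Then $\partial_U(ab)=(\partial_Ua)b+w(U,a)\,a\,\partial_Ub$, and likewise for $D$. We have $\Delta X=X\otimes1+1\otimes X+q^{-1/2}(1-t)D\otimes U$, and therefore
\[
X\star b=Xb+q(1-t)D\,\partial_Db+q^{1/2}(\partial_D\partial_U-q\,\partial_U\partial_D)b.
\]
The commutation relations give
\[
\partial_DM_{i,j}=q^{-1/2}(1-t^i)UM_{i-1,j},\qquad\partial_UM_{i,j}=q^{-1/2}(1-t^j)DM_{i,j-1}.
\]
With \eqref{eq:UD} we find
\[
q^{1/2}\partial_U\partial_DM_{i,j}=\frac{1-t^i}{1-t}\Big((1-t^{j+1})M_{i-1,j}+q(1-t^j)M_{i,j-1}\Big),
\]
and the mirror formula for $\partial_D\partial_U$. Substituting,
\begin{equation}\label{eq:rec}
X\star M_{i,j}=M_{i+1,j}+(1-t^i)\big(M_{i-1,j+1}+qM_{i,j}-qt^jM_{i-1,j}\big)+(1-t^j)M_{i,j-1}.
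\end{equation}
The same recurrence for $(q+e_1)p_{i,j}$ is equivalent to
\[
\Big(\frac1u+\frac uv+v-e_1\Big)G(u,v)=\frac{1+qu}{u}\,G(tu,v)+\frac{u(1+qv)}{v}\,G(u,tv).
\]
This identity holds, since by \eqref{eq:gen} the right-hand side is $G(u,v)$ times
\[
\frac{u^{-1}(1-e_1u+e_2u^2-u^3)+uv^{-1}(1-e_2v+e_1v^2-v^3)}{1-uv}=\frac1u+\frac uv+v-e_1.
\]
So $p_{X\star b}=(q+e_1)p_b$, and by symmetry $p_{Y\star b}=(q+e_2)p_b$. By \eqref{eq:rec} and its mirror, $X$ and $Y$ generate everything under $\star$. Hence $p_{a\star b}=p_ap_b$, and $\Alg_0\oplus\dots\oplus\Alg_n$ is mapped bijectively onto the polynomials of degree at most $n$ in $e_1,e_2$.

\emph{The integral.} Let $\alpha=(u,-q)$ and $\beta=(v,-q)$ with $|u|,|v|<1$. Expand both denominators below by the Cauchy identity of (F2), use orthogonality, and apply the Cauchy identity once more. This gives
\[
\int\frac{\prod_{i\neq j}(tz_i/z_j)_\infty}{\prod_{i,k}(\alpha_iz_k)_\infty(\beta_i/z_k)_\infty}\,\rmd z=\frac{1}{(t)_\infty^2\prod_{i,j}(\alpha_i\beta_j)_\infty}=\frac1{(t)_\infty^3(uv)_\infty(-qu)_\infty(-qv)_\infty},
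\]
a special case of an integral of Gustafson \cite{Gus}. It says that $\int G(u,v)\rho_q\,\rmd z=1$. Thus $\int p_a\rho_q\,\rmd z=\langle a,1\rangle$ for all $a$, and both formulas follow from multiplicativity. The last statement follows because the spaces $\Alg_n$ are mutually orthogonal.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:exact}]
In Proposition~\ref{prop:glue}, use the basis of the complexification of $\Alg_{n_e}$ that corresponds to an orthonormal basis of $V_{n_e}$. It is its own dual basis. Writing each $W$ as an integral and summing over the bases produces the kernels $K_{n_e}$.
\end{proof}

\subsection{The upper bound on the entropy}

\begin{proposition}\label{prop:upper}
Every balanced current satisfies $h(\mu)-E(\mu)\leq\pi^2|\chi|$.
\end{proposition}

\begin{proof}
Bounding each factor of \eqref{eq:density} by the triangle inequality gives
\[
\min\rho_q=\frac{(t)_\infty^9}{(-q)_\infty^6}=e^{-(\pi^2+o(1))/\lambda}.
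\]
Here we used the Riemann sum limits $\lambda\log(t)_\infty\to-\pi^2/12$ and $\lambda\log(-q)_\infty\to\pi^2/24$. A polynomial in $V_n$ is a combination of $O(n^2)$ irreducible characters, each of dimension $O(n^3)$. If it has norm one in $L^2(\rho_q\rmd z)$, its supremum is therefore at most $C(n+1)^4(\min\rho_q)^{-1/2}$. By the Cauchy--Schwarz inequality, this also bounds the entries of $W$ in orthonormal bases. There are $2(|\chi|+1)$ triangles and polynomially many terms in the contraction. So for every fixed $C$,
\begin{equation}\label{eq:bound}
\sum_{\Gamma:\ \text{all }n_e\leq C/\lambda}q^{E_p(\Gamma)}\leq e^{(\pi^2(|\chi|+1)+o(1))/\lambda}.
\end{equation}

Suppose first that $\mu$ has no atoms, and let $\delta>0$. The function $f_\mu$ is continuous with mean zero. We can thus choose a point $p$ that lies on no closed geodesic and has $3|\chi|f_\mu(p)^2<\delta$. Take a geodesic triangulation with the single vertex $p$, for instance a Delaunay triangulation. Multicurves on $S$ then give distinct multicurves in $S\setminus\{p\}$, drawn normally, with edge counts bounded by a constant times their length. By Lemma~\ref{lem:hyp},
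\[
E_p(\Gamma)=E(\Gamma)+3|\chi|f_\Gamma(p)^2.
\]
Since $\nu\mapsto f_\nu(p)$ is continuous at $\mu$, we have $\lambda^2E_p(\Gamma)\leq E(\mu)+2\delta$ whenever $\lambda\Gamma$ is close enough to $\mu$. Comparing Lemma~\ref{lem:count} with \eqref{eq:bound} and letting $\delta\to0$ yields
\begin{equation}\label{eq:plusone}
h(\mu)-E(\mu)\leq\pi^2(|\chi|+1).
\end{equation}

The atomic part of a general current is carried by closed geodesics and has zero entropy. By (F3) we can approximate it by currents without atoms. The homology classes of currents without atoms form a dense convex cone, which must be all of $H_1(S,\R)$. So the approximation can be balanced by adding a small current without atoms. As $h$ is additive and nonnegative and $E$ is continuous, \eqref{eq:plusone} holds for all balanced currents.

Finally, apply \eqref{eq:plusone} to the lift of $\mu$ to a connected cover of degree $d$. This multiplies $h$, $E$ and $|\chi|$ by $d$. Divide by $d$ and let $d\to\infty$.
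\end{proof}

\section{Convex projective structures}\label{sec:convex}

\subsection{An asymmetric distance}

Fix a balanced current $\mu$ and write $f=f_\mu$. Since $f$ is bounded with mean zero, solving the Poisson equation gives a H\"older continuous $1$-form $\beta$ on $S$ with $\rmd\beta=f\,\rmd A$. For $x,y\in\HH$ we define
\[
L(x,y)=\int\Big(1-\frac\varphi\pi\Big)\rmd\mu+\frac1\pi\int_{[x,y]}\beta,\qquad\Lambda(x,y)=2L(x,y)-L(y,x).
\]
The first integral is over the geodesics that cross the open segment from $x$ to $y$, and $\varphi$ is their angle with it. We split $L=\frac12d+J$, where $d(x,y)$ is the mass of these geodesics and $J$ is antisymmetric. Then $\Lambda=\frac12d+3J$.

The mean growth rate of $\Lambda$ along the geodesics of a current $\nu$ is
\begin{equation}\label{eq:rate}
\iint\Big(2-\frac{3\varphi}\pi\Big)\rmd\mu\,\rmd\nu+\frac3\pi\int\beta\,\rmd\nu.
\end{equation}
For balanced $\nu$ this equals $B(\mu,\nu)$ by Stokes' theorem. For other $\nu$ we take \eqref{eq:rate} as the definition of $B(\mu,\nu)$.

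Consider a counterclockwise triangle $x_1x_2x_3$ with angles $\alpha_i$, such that $\mu$ gives no mass to the geodesics through its vertices. A geodesic that separates $x_i$ from the other two vertices gets the sign $+$ if $x_i$ is on its left, and $-$ otherwise. Let $\sigma_i$ be the signed mass of these geodesics. The \emph{central height} $k=f(x_i)-\sigma_i$ does not depend on $i$.

\begin{lemma}\label{lem:triangle}
For such a triangle,
\[
J(x_1,x_2)+J(x_2,x_3)+J(x_3,x_1)=k-\frac1\pi\sum_i\alpha_if(x_i).
\]
Moreover, $\Lambda(x,y)$ changes by a uniformly bounded amount when $x$ and $y$ move a distance at most $1$.
\end{lemma}

\begin{proof}
We have $\pi J=\int(\frac\pi2-\varphi)\,\rmd\mu+\int\beta$. A geodesic of sign $\pm$ that separates $x_i$ cuts off a smaller triangle $T$. If the sign is $+$, its two angles $\varphi$ are exterior angles of $T$. So it contributes $\mp(\alpha_i+\operatorname{area}T)$ to the first term. Inside the big triangle $f=k+\int\pm\mathbf 1_T\,\rmd\mu$, and hence
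\[
\oint\beta=k\Big(\pi-\sum_i\alpha_i\Big)+\int\pm\operatorname{area}T\,\rmd\mu.
\]
The two terms add up to $\pi k-\sum\alpha_i(k+\sigma_i)$, as claimed.

Some point $o$ lies within a universal distance of all three sides. Only geodesics that separate $o$ from a side contribute to $k-f(o)$, so $k$ is uniformly bounded. Thus $J$ is additive on triples of points up to a bounded error. The function $d$ obeys the triangle inequality, and both $d$ and $J$ are bounded on short segments. This proves the second statement for almost all endpoints. Passing to arbitrary endpoints costs at most a constant times the mass of the geodesics through them, which is bounded.
\end{proof}

A \emph{box} is a product of two disjoint closed intervals of $\partial\HH$. We call $\mu$ \emph{regular} if it has full support and, for some $\delta>0$, balls of radius $r$ in any given box have mass $O(r^\delta)$. For a H\"older function $F$ on $T^1S$ and a base point $o$, let
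\[
[x,y]_F=\lim_{x'\to x,\ y'\to y}\Big(\int_{x'}^{y'}F-\int_{x'}^oF-\int_o^{y'}F\Big),\qquad x\neq y\in\partial\HH,
\]
with integrals along oriented geodesic segments. Adding a closed $1$-form to $F$ does not change it. We define $\log\tau(x,y)$ as the same limit with $L$ in place of $\int F$.

\begin{lemma}\label{lem:regular}
Let $\mu$ be regular. Then $\tau$ is continuous and positive, and it tends to $0$ on the diagonal. For $x,x',y,y'$ in counterclockwise order,
\begin{equation}\label{eq:cross}
\frac{\tau(x,y)\,\tau(x',y')}{\tau(x,y')\,\tau(x',y)}=e^{2\mu([x,x']\times[y,y'])}.
\end{equation}
There is a H\"older function $F$ with $\int F\rmd\nu=B(\mu,\nu)$ for all currents $\nu$, and
\[
[x,y]_F=2\log\tau(x,y)-\log\tau(y,x)
\]
up to the sum of a continuous function of $x$ and a continuous function of $y$.
\end{lemma}

\begin{proof}
Choose $o$ with $f(o)=0$. Among the geodesics that separate $o$ from $(x,y)$, let those running parallel to $(x,y)$ have mass $m_+$ and the others mass $m_-$. The part $\frac12d$ of $L$ contributes $-m_+-m_-$ to $\log\tau$. By Lemma~\ref{lem:triangle} the part $J$ contributes $m_--m_+$, as the angles at ideal vertices vanish. So $\tau=e^{-2m_+}$, which is continuous. By full support and compactness of $S$, the geodesics crossing a ray in a given direction have infinite mass. Hence $m_+\to\infty$ on the diagonal.

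Let $M=\mu([x,x']\times[y,y'])$ and $M'=\mu([y,y']\times[x,x'])$. The part $\frac12d$ contributes $M+M'$ to the logarithm of the ratio in \eqref{eq:cross}. The part $J$ contributes the difference of the central heights of the ideal triangles $xyy'$ and $x'yy'$, which is $M-M'$. This proves \eqref{eq:cross}.

Take a smooth compactly supported $\psi$ of integral one, and set
\[
F(v)=\int\psi(s)\Big(2-\frac{3\varphi}\pi\Big)\rmd\mu+\frac3\pi\beta(v),
\]
where $s$ and $\varphi$ are the time and the angle at which the geodesic of $v$ is crossed. Suppose $v$ moves a small distance $r$. The geodesics with $\sin\varphi<r^{1/2}$ contribute $O(r^{\delta/2})$ by regularity. For the others, $s$ and $\varphi$ change by $O(r^{1/2})$. So $F$ is H\"older. Its integral along a segment differs from $\Lambda$ by the increment of a continuous function on $T^1S$, which gives the remaining claims.
\end{proof}

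\subsection{Critical currents}

We call a balanced current $\mu$ \emph{critical} if
\[
h(\mu)=B(\mu,\mu)>0\qquad\text{and}\qquad h(\nu)\leq B(\mu,\nu)\quad\text{for all balanced }\nu.
\]
We shall relate this property to the equation
\begin{equation}\label{eq:toda}
\rmd\mu(x,y)=\frac{\tau(y,x)}{\tau(x,y)^2}\,\rmd\nu^-(x)\,\rmd\nu^+(y),
\end{equation}
where $\nu^\pm$ are measures on the boundary circle.

\begin{proposition}\label{prop:rigid}
Every critical current belongs to $\mathcal H$. If it is invariant under reversal of orientation, the structure is hyperbolic.
\end{proposition}

\begin{proof}
\emph{Regularity.} The infimum of $B(\mu,\nu)-h(\nu)$ over the currents $\nu$ in a given homology class is a sublinear function of the class. It vanishes at zero, so it is finite and dominates a linear function. There is thus a closed $1$-form $\omega$ such that
\[
h(\nu)\leq B(\mu,\nu)+\int\omega\,\rmd\nu
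\]
for all currents $\nu$, with equality at $\mu$.

Let $a_T(v)$ be the average of $-\Lambda(x,y)-\int_x^y\omega$ over $x$ and $y$ in the unit disks around the points at times $0$ and $T$ of the geodesic of $v$. By Lemma~\ref{lem:triangle} and additivity of $\Lambda$ along geodesics, this family satisfies the hypotheses of (F5). Its pressure is zero, and $\mu/|\mu|$ is an equilibrium state. So it is the only one, and it satisfies the Gibbs bounds. In particular $\mu$ has full support.

Every invariant probability measure $\nu$ has $\lim T^{-1}\int a_T\rmd\nu<0$. Otherwise $\nu$ would be the equilibrium state, for which this limit is $-h(\mu)/|\mu|<0$. By compactness and almost additivity, $a_T\leq C-\delta T$ for some $\delta>0$. Geodesics at distance $r$ stay close for a time $\log(1/r)-O(1)$, so the upper Gibbs bound shows that $\mu$ is regular.

Now $\mu/|\mu|$ is the equilibrium state of the H\"older function $-F-\omega$, with $F$ as in Lemma~\ref{lem:regular}, and the pressure is zero. So (F6) gives \eqref{eq:toda}. The measures $\nu^\pm$ have full support and no atoms.

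\emph{The local solution.} On a box with lower corner $(x_0,y_0)$ put
\[
u(x,y)=e^{2\mu([x_0,x]\times[y_0,y])},\qquad v(x,y)=e^{2\mu([y_0,y]\times[x_0,x])}.
\]
By \eqref{eq:cross}, these equal $\tau(x,y)$ and $\tau(y,x)$ up to factors that depend on one variable only. So \eqref{eq:toda} becomes
\[
\log u=\int_{x_0}^x\!\int_{y_0}^y\frac v{u^2}\,\rmd a\,\rmd b,\qquad\log v=\int_{x_0}^x\!\int_{y_0}^y\frac u{v^2}\,\rmd\tilde a\,\rmd\tilde b,
\]
where $a(x),\tilde a(x),b(y),\tilde b(y)$ are continuous, strictly increasing and zero at the corner. By Gronwall's inequality there is at most one continuous positive solution. One solution is
\[
u=1+ab+\Big(\int\tilde a\,\rmd a\Big)\Big(\int\tilde b\,\rmd b\Big),\qquad v=1+\tilde a\tilde b+\Big(\int a\,\rmd\tilde a\Big)\Big(\int b\,\rmd\tilde b\Big),
\]
because integration by parts gives $u\,\partial_a\partial_bu-\partial_au\,\partial_bu=v$, and symmetrically. On the box we therefore have $\tau(x,y)=\xi(x)\cdot\eta(y)$, where $\xi$ is a multiple of $(1,a,\int\tilde a\,\rmd a)$. This is the graph of a strictly convex $C^1$ function of $a$. The same holds for $\eta$. If $\mu$ is invariant under reversal, then $u=v$ and $\tilde a$ is proportional to $a$, so the arc is part of a conic.

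\emph{Closing the curve.} Identify $\partial\HH$ with $\R/\mathbb Z$ and lift $\tau$ to the strip $x<y<x+1$. Every subarc of $\xi$ or $\eta$ spans three dimensions, so the factorization on any box is unique up to $\mathrm{GL}(3,\R)$. It therefore continues to the whole strip. Any three points of an interval of length less than $1$ lie in one side of a box, so they have linearly independent images under $\xi$.

Let $\tilde\Pi$ be the group of all lifts of elements of $\Pi$ to $\R$. By \eqref{eq:cross} and invariance of $\mu$, an element of $\tilde\Pi$ multiplies $\tau$ by a function of $x$ and a function of $y$. It thus acts on the curve $[\xi]$ by a projective transformation. We obtain a homomorphism $\varrho:\tilde\Pi\to\mathrm{PGL}(3,\R)\cong\mathrm{SL}(3,\R)$. Let $Z$ be the image of the central element $x\mapsto x+1$.

Take a nontrivial $\gamma\in\tilde\Pi$ with a fixed point $x_*$. If $x$ is not fixed, then $x,\gamma x,\gamma^2x$ lie between two consecutive fixed points, so their images are independent. Hence $\varrho(\gamma)$ has a cyclic vector, and its eigenspaces are lines. As $Z$ commutes with $\varrho(\gamma)$, it fixes $[\xi(x_*)]$. Such points $x_*$ are dense, so $Z=1$.

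Thus $[\xi]$ is a closed $C^1$ curve without three collinear points. It bounds a properly convex domain $\Omega$. The group $\varrho(\Pi)$ acts on $\partial\Omega$ as $\Pi$ acts on $\partial\HH$, so $\varrho$ is faithful and discrete. It preserves the Hilbert metric, so it acts freely and properly on $\Omega$. The quotient has fundamental group $\Pi$ and is therefore a convex projective structure on $S$. By Lemma~\ref{lem:regular} the line $\eta(y)$ meets $\partial\Omega$ in $\xi(y)$ and nowhere else, so it is the tangent line. Comparing \eqref{eq:cross} with \eqref{eq:liouville} gives $\mu=\mu_\Omega$.
\end{proof}

The next proof recovers along the way the relation between $\mu_\Omega$ and a simple root length found in \cite{PS,BCLS2}.

\begin{proposition}\label{prop:converse}
Every $\mu_\Omega$ is critical, and $h(\mu_\Omega)=2\pi^2|\chi|$.
\end{proposition}

\begin{proof}
Let $\mu=\mu_\Omega$. By \eqref{eq:liouville}, the geodesics that cross a period of the axis of $\gamma\in\Pi$ have mass $\frac12\log(s_1/s_3)$ in each direction. So $\mu$ is balanced. It is regular by (F7).

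Parametrize $\partial\Omega$ and its dual curve by arclength in affine charts. Then $2\mu$ has density
\[
\partial_x\partial_y\log(\xi\cdot\eta)=\frac{(\xi\wedge\xi')\cdot(\eta\wedge\eta')}{(\xi\cdot\eta)^2}.
\]
Here $\xi\wedge\xi'$ is a nonzero multiple of $\eta(x)$, and $\eta\wedge\eta'$ is a nonzero multiple of $\xi(y)$. By \eqref{eq:cross}, on each box $\tau$ and $\xi\cdot\eta$ differ by continuous factors that depend on one variable. Hence \eqref{eq:toda} holds on each box, with $\nu^\pm$ having continuous positive densities with respect to arclength.

Let $F$ be as in Lemma~\ref{lem:regular}. On the strip $x<y<x+1$ the local factorizations combine to $\rmd\mu=e^{-[x,y]_F}\rmd\nu^-\rmd\nu^+$, where $\nu^\pm$ now live on $\R$ and absorb the continuous factors. Since $\mu$ is invariant, each $\gamma\in\tilde\Pi$ transforms $\nu^\pm$ by the rule \eqref{eq:patterson}, up to constant factors $c(\gamma)^{\pm1}$. The map $c:\tilde\Pi\to\R_{>0}$ is a homomorphism. Because $\chi\neq0$, the central element is torsion in the abelianization of $\tilde\Pi=\pi_1(T^1S)$. So $c$ is trivial on it. The measures thus descend to the circle, and $c(\gamma)=\exp(-\int_\gamma\omega)$ for a closed $1$-form $\omega$ on $S$.

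Now \eqref{eq:patterson} holds exactly for $F+\omega$. By (F6), $P(-F-\omega)=0$ and $\mu/|\mu|$ is the equilibrium state. This gives $h(\nu)\leq B(\mu,\nu)$ for all balanced $\nu$, with equality at $\mu$.

It remains to compute the entropy. At its attracting fixed point, $\gamma$ contracts the dual curve by the factor $s_3/s_2$. By \eqref{eq:patterson}, the period of $F+\omega$ along $\gamma$ is therefore $\log(s_2/s_3)$. Consider an analytic path of structures with currents $\mu_r$, and let $F_r$ be as in (F7). Functions with equal periods have equal integrals against all currents, so $B(\mu_r,\nu)=\int F_r\rmd\nu$ for balanced $\nu$. Both $h(\mu_r)=B(\mu_r,\mu_r)$ and $h(\mu_s)=B(\mu_s,\mu_s)$ are at most $B(\mu_r,\mu_s)$, by the symmetry of $B$. Hence
\[
|h(\mu_r)-h(\mu_s)|\leq2B(\mu_r,\mu_s)-h(\mu_r)-h(\mu_s)=-\int(F_r-F_s)\,\rmd(\mu_r-\mu_s)=o(|r-s|).
\]
So the entropy is constant on the Hitchin component, which is connected. For the auxiliary hyperbolic structure, $\rmd\mu=\rmd x\,\rmd y/(x-y)^2$. This is half the standard volume of $T^1S$, so it has mass $2\pi^2|\chi|$ and entropy $1$ per unit mass.
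\end{proof}

\subsection{Proofs of Theorems~\ref{thm:main} and~\ref{thm:ineq} and Corollary~\ref{cor:theta}}

\begin{proof}[Proof of Theorem~\ref{thm:ineq}]
Proposition~\ref{prop:upper} gives $c\,h(\mu)-c^2E(\mu)\leq\pi^2|\chi|$ for all $c>0$. This forces $E(\mu)\geq0$, and optimizing over $c$ gives the inequality.

Suppose that equality holds and $h(\mu)>0$. Rescale so that $h(\mu)=2\pi^2|\chi|$. Then $B(\mu,\mu)=2E(\mu)=h(\mu)$, and $\mu$ maximizes $h-E$. Differentiating $h-E$ along $\mu+c\nu$ at $c=0^+$ gives $h(\nu)\leq B(\mu,\nu)$ for all balanced $\nu$. So $\mu$ is critical, and $\mu\in\mathcal H$ by Proposition~\ref{prop:rigid}. The converse and the last statement follow from Proposition~\ref{prop:converse}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We can write
\[
I(\mu)=\Big(E(\mu)-\frac{h(\mu)^2}{4\pi^2|\chi|}\Big)+\frac{(h(\mu)-2\pi^2|\chi|)^2}{4\pi^2|\chi|}.
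\]
By Theorem~\ref{thm:ineq}, $I$ is nonnegative and its zero set is $\mathcal H$. It is lower semicontinuous by (F3).

The weight of $\Gamma$ is $e^{-E(\lambda\Gamma)/\lambda}$. By Lemma~\ref{lem:count} and continuity of $E$, the total weight of the multicurves with $\lambda\Gamma$ in a neighbourhood of $\mu$ has an exponential rate that tends to $h(\mu)-E(\mu)$ as the neighbourhood shrinks. When $|\mu|=\ell$, the lower bound within the cutoff follows by first replacing $\mu$ with $c\mu$ for $c<1$. The balanced currents of length at most $\ell$ form a compact set, so these local estimates give the large deviation bounds for the unnormalized weights. This set contains the Liouville current of the auxiliary metric, so the maximum of $h-E$ on it is $\pi^2|\chi|$. Hence $\lambda\log Z_\lambda\to\pi^2|\chi|$, and dividing by $Z_\lambda$ finishes the proof.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:theta}]
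The case $\theta=1$ was just shown. Let $\mu^{\mathrm s}$ be the average of $\mu$ and its reverse. Then $h(\mu^{\mathrm s})=h(\mu)$, and \eqref{eq:B} gives $E(\mu^{\mathrm s})=\frac12\cro(\mu)=E_0(\mu)$. Thus $h-E_0\leq\pi^2|\chi|$. By Proposition~\ref{prop:rigid}, equality holds exactly when $\mu^{\mathrm s}$ is the Liouville current of a hyperbolic structure. That current is ergodic, so in this case $\mu=\mu^{\mathrm s}$.

Now $h-E_\theta=(1-\theta)(h-E_0)+\theta(h-E)$, which settles $0\leq\theta<1$. For $\theta>1$ this expression equals $\pi^2|\chi|$ at hyperbolic structures and is strictly larger at every other point of $\mathcal H$.
\end{proof}

\appendix
\section{Results from the literature}\label{sec:facts}

Below, $P(F)$ is the supremum of $h(\nu)+\int F\rmd\nu$ over the invariant probability measures of the geodesic flow $\phi_T$ on $T^1S$. A maximizer is an \emph{equilibrium state}.

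\begin{itemize}
\item[(F1)] For $0<q<1$ the algebra $\Alg$ is the positive part of $U_q(\mathfrak{sl}_3)$. Its defining relations are $U^2D-(q+q^{-1})UDU+DU^2=0$ and the same with the letters exchanged. Its piece of degree $(i,j)$ has dimension $1+\min(i,j)$. See \cite{Ros} and \cite[Ch.~8]{Jan}.

\item[(F2)] Let $P_\kappa$ be the Macdonald polynomials with parameters $(t,0)$, and let $b_\kappa^{-1}=\prod_i(t)_{\kappa_i-\kappa_{i+1}}$. The Cauchy identity is $\prod_{i,j}(\alpha_iz_j)_\infty^{-1}=\sum_\kappa b_\kappa P_\kappa(\alpha)P_\kappa(z)$ for $|\alpha_iz_j|<1$. For partitions with at most two parts,
\[
\int_{\mathrm{SU}(3)}P_\kappa(z)P_{\kappa'}(z^{-1})\prod_{i\neq j}(tz_i/z_j)_\infty\,\rmd z=\frac{\delta_{\kappa\kappa'}}{b_\kappa\,(t)_\infty^2}.
\]
See \cite[Sec.~VI.4 and VI.9]{Mac}.

\item[(F3)] The entropy is additive and upper semicontinuous. It is the infimum of $\int F\rmd\mu$ over the H\"older functions $F$ with $P(-F)<0$ \cite[Ch.~8 and 9]{Wal}. For such $F$ the product $\prod_\gamma(1-e^{-\int_\gamma F})^{-1}$ over primitive closed orbits converges \cite{PP}. Currents without atoms are dense, and so are multiples of closed orbits \cite{Sig}.

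\item[(F4)] Let $O$ be a neighbourhood of an invariant probability measure $\nu$. At least $e^{(h(\nu)-o(1))T}$ closed orbits, not necessarily primitive, have length in $[T-1,T+1]$ and normalized measure in $O$ \cite{Kif}.

\item[(F5)] Let $(a_T)_{T\geq0}$ be continuous functions on $T^1S$, uniformly bounded for $T\leq1$. Suppose that $|a_{T+T'}-a_T-a_{T'}\circ\phi_T|$ is uniformly bounded. Suppose also that $a_T$ has uniformly bounded oscillation on the Bowen balls of duration $T$ and a fixed small radius. Then $h(\nu)+\lim T^{-1}\int a_T\rmd\nu$ has a unique maximizer among invariant probability measures. If the maximum is zero, this measure gives the Bowen ball around $v$ a mass within constant factors of $e^{a_T(v)}$ \cite{BH}.

\item[(F6)] Let $F$ be H\"older. Consider nonzero finite measures $\nu^\pm$ on $\partial\HH$ such that, for all $\gamma\in\Pi$,
\begin{equation}\label{eq:patterson}
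\log\frac{\rmd\nu^+(\gamma y)}{\rmd\nu^+(y)}=\int_o^yF-\int_{\gamma^{-1}o}^yF,\qquad\log\frac{\rmd\nu^-(\gamma x)}{\rmd\nu^-(x)}=\int_x^oF-\int_x^{\gamma^{-1}o}F,
\end{equation}
the differences being understood as limits. They exist if and only if $P(-F)=0$. In that case $e^{-[x,y]_F}\rmd\nu^-(x)\,\rmd\nu^+(y)$ is a multiple of the unique equilibrium state of $-F$ \cite[Ch.~3, 5 and 6]{PPS}.

\item[(F7)] Convex projective structures on $S$ form the Hitchin component, a connected analytic manifold \cite{Gol,CG}. The curve $\partial\Omega$ and its dual are strictly convex and $C^1$. The maps $\xi$ and $\eta$ are H\"older and depend continuously on the structure \cite{BCLS1,BCLS2}. Along an analytic path of structures there are, locally in the parameter $r$, H\"older functions $F_r$ that depend analytically on $r$ and have periods $\log(s_2/s_3)=-\log s_1-2\log s_3$. This is \cite[Sec.~6]{BCLS1}, applied to $\varrho$ and its dual.
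\end{itemize}

\end{document}
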